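\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

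\begin{document}

\title[Smoothness of value functions and game trees]
{Singular value functions for games with two actions per player,
and the game trees for which the Evans--Krylov theorem holds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the value function of a uniformly nondegenerate stochastic
differential game can have unbounded second-order derivatives when each player
has only two actions. Namely, there are four elliptic operators with constant
coefficients such that the equation
$\min(\max(L_0u,L_2u),\max(L_1u,L_3u))=0$ has a nonzero solution which is
homogeneous of degree less than two.

We also find all finite trees of alternating minima and maxima for which the
solutions are classical in every dimension and for every choice of operators
at the leaves. They are the trees in which no vertex has two nonterminal
children.
\end{abstract}

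\maketitle

\section{Introduction}

This paper is about the smoothness of value functions of uniformly
nondegenerate stochastic differential games in which both players act on the
diffusion. We prove that second-order derivatives can blow up already in the
smallest game that is not a control problem, the one with two actions for each
player (Theorem~\ref{thm:22} and Corollary~\ref{cor:game}). We also determine
exactly which finite arrangements of moves rule out such singularities
(Theorem~\ref{thm:tree}).

Krylov \cite{Kr14} obtained Lipschitz estimates for value functions and showed
that, in the whole space, they lie within $N/K$ of value functions whose
second-order derivatives are bounded by $NK$. Behind such approximations stands
the question of which games have smooth value functions in the first place.
With one player the equation is convex or concave, and its solutions are of
class $C^{2+\chi}$ by the theorem of Evans \cite{Ev} and Krylov \cite{Kr82}.
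With two players the general theory gives $C^{1+\chi}$; see \cite{CC95}.

Nadirashvili and Vl\u adu\c t \cite{NV07} found the first nonclassical
solutions of uniformly elliptic equations $F(D^2u)=0$. Examples in dimension
five are in \cite{NTV,NV13}, and Chu \cite{Ch1,Ch2} has recently given new
families and examples with large singular sets. In these works one writes down
a function built from a special cubic form and then constructs an operator
vanishing on its Hessians. The resulting games have infinitely many actions,
and the form of the equation cannot be prescribed.

In the positive direction, Cabr\'e and Caffarelli \cite{CC03} proved
$C^{2+\chi}$ regularity for the minimum of a concave and a convex operator.
Their motivating example was the three-operator equation
$\min(L_1u,\max(L_2u,L_3u))=0$. Other nonconvex equations with estimates of
second-order derivatives are treated in \cite{CY,Ko,Co}. Guti\'errez and Huang
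\cite{GH} prove partial regularity for several classes of Isaacs equations and
survey the subject. For Bellman equations with finitely many operators,
Fern\'andez-Real \cite{FR} constructs solutions of homogeneity between two and
three. As far as we know, the case of two actions for each player has been
open.

Our construction uses no cubic forms. The solution is a function of the Gram
matrix of $m$ vectors in $\bR^n$, with $m$ fixed and $n$ large. The optimally
controlled process then has four metastable regimes, in the sense of Freidlin
and Wentzell \cite{FW}, and the singularity is produced by the exponentially
rare transitions between them. The proof is analytic. It is a reduction of
Lyapunov--Schmidt type to a system of matrix equations, and it relies on
Savin's theorem on small perturbation solutions \cite{Sa}. Our regularity
result extends \cite{CC03} to any number of alternations. From \cite{CC03} we
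take the idea that the convex part of the operator yields a subsolution to
which the weak Harnack inequality applies. We turn this into a Liouville
theorem suitable for induction and conclude by a blow-up argument in the manner
of Simon \cite{Si}.

The results are stated in Section~\ref{sec:main} and discussed in
Section~\ref{sec:comments}. Section~\ref{sec:ideas} explains the construction
informally. We solve the matrix equations in Section~\ref{sec:matrix}, prepare
the analytic tools in Section~\ref{sec:gram}, and build the singular solutions
in Section~\ref{sec:sing}. Section~\ref{sec:reg}, which can be read
independently, contains the proof of regularity.

\section{Main results}\label{sec:main}

Let $\bS_d$ be the space of symmetric $d\times d$ matrices, with
$\la A,B\ra=\tr AB$. We call $F:\bS_d\to\bR$ \emph{$\delta_0$-elliptic} if
\[
\delta_0\tr M'\le F(M+M')-F(M)\le\delta_0^{-1}\tr M'
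\qquad\text{whenever } M'\ge0,
\]
and we write $F[u]=F(D^2u)$. Solutions are continuous viscosity solutions. By a
\emph{linear operator} we mean $Lu=\la a,D^2u\ra$ with a constant positive
definite matrix $a$.

\begin{theorem}\label{thm:22}
There exist an integer $m$ and $\delta_0>0$ with the following property. For
every sufficiently large $n$ and $d=mn$ there are $\delta_0$-elliptic linear
operators $L_0,\dots,L_3$, a number $\gamma\in(1,2)$, and an even function
$u\not\equiv0$, homogeneous of degree $\gamma$, such that
\begin{equation}\label{eq:22}
\min\big(\max(L_0u,L_2u),\max(L_1u,L_3u)\big)=0\qquad\text{in }\bR^d.
\end{equation}
In particular, $u$ is not of class $C^{1,1}$ in any neighborhood of the origin.
\end{theorem}

A \emph{game tree} is a finite rooted tree in which every nonterminal vertex
has at least two children and is marked $\min$ or $\max$, the marks alternating
along every path from the root. Attach to each leaf $e$ an expression
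$L^eu+f^e$, where $L^e$ is a linear operator and $f^e$ is a constant. Taking
the indicated minima and maxima from the leaves to the root, we get an Isaacs
operator $F[u]$. We call the tree a \emph{centipede} if no vertex has more than
one nonterminal child.

\begin{theorem}\label{thm:tree}
Let a game tree be given.

{\rm(i)} If it is a centipede and the $L^e$ are $\delta_0$-elliptic, then every
bounded solution of $F[u]=0$ in $B_1\subset\bR^d$ satisfies
\begin{equation}\label{eq:est}
\|u\|_{C^{2+\chi}(B_{1/2})}\le N\sup_{B_1}|u|,
\end{equation}
where $\chi\in(0,1)$ and $N$ depend only on $d$, $\delta_0$, and the height of
the tree.

{\rm(ii)} If it is not a centipede, then for some $d$ and some linear operators
$L^e$, with $f^e=0$, the equation $F[u]=0$ has a nonzero solution in $\bR^d$
which is homogeneous of degree $\gamma\in(1,2)$.
\end{theorem}

Assertion (i) does not require the number of leaves to be finite. Let $\cN_0$
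consist of the two constants $\pm\infty$. For $k\ge1$ let $\cN_k$ consist of
the functions
\[
\min(H,F)\ \text{ with $H$ concave},\qquad
\max(H,F)\ \text{ with $H$ convex},
\]
where $F\in\cN_{k-1}$ and $H$ is either $\delta_0$-elliptic or identically
$\pm\infty$. The operator of a centipede of height $k\ge1$ belongs to $\cN_k$,
so that (i) is contained in the next result.

\begin{theorem}\label{thm:nested}
If $F\in\cN_k$ is finite, then \eqref{eq:est} holds for all bounded solutions
of $F[u]=0$ in $B_1$, with $\chi$ and $N$ depending only on $d$, $\delta_0$,
and $k$.
\end{theorem}

Finally, consider the game of \cite{Kr14} in the whole space with unit discount
rate:
\[
dx_t=\sigma^{\alpha_t\beta_t}\,dw_t+b^{\alpha_t\beta_t}(x_t)\,dt,\qquad
v(x)=\inf_{\boldsymbol\beta}\sup_{\alpha_\cdot}
E_x^{\alpha_\cdot\boldsymbol\beta(\alpha_\cdot)}
\int_0^\infty f^{\alpha_t\beta_t}(x_t)e^{-t}\,dt,
\]
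where $\boldsymbol\beta$ runs through the nonanticipating strategies.

\begin{corollary}\label{cor:game}
There is such a game with $\alpha,\beta\in\{1,2\}$, constant invertible
$\sigma^{\alpha\beta}$, and bounded Lipschitz $b^{\alpha\beta}$ and
$f^{\alpha\beta}$, whose value function is not of class $C^{1,1}$ in any
neighborhood of the origin.
\end{corollary}

\begin{proof}
Take $u$ from Theorem~\ref{thm:22}. After relabeling,
$\max_\alpha\min_\beta L^{\alpha\beta}(-u)=0$ with
$L^{\alpha\beta}=\la a^{\alpha\beta},D^2\ra$. Put $\Psi=1+|x|^2$,
$\bar v=-u/\Psi$, and
\[
\sigma^{\alpha\beta}=(2a^{\alpha\beta})^{1/2},\qquad
b^{\alpha\beta}=2a^{\alpha\beta}D\Psi/\Psi,\qquad
f^{\alpha\beta}=(1+L^{\alpha\beta}\Psi/\Psi)\bar v.
\]
Since $u\in C^1$ (see \cite{CC95}) and $\gamma<2$, these functions are bounded
and Lipschitz. By the product rule,
$\max_\alpha\min_\beta[L^{\alpha\beta}\bar v+b^{\alpha\beta}\cdot D\bar v
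-\bar v+f^{\alpha\beta}]=0$. The only bounded uniformly continuous solution of
this equation is the value function \cite{FS,Sw}. Hence $v=\bar v$.
\end{proof}

\section{Comments and examples}\label{sec:comments}

\begin{example}
The equation $\min_i\max_{j\le k_i}L^{ij}u=0$ has only classical solutions, for
all $d$ and all $L^{ij}$, if and only if at most one $k_i$ exceeds $1$. Thus
the theorem of \cite{CC03} is optimal among equations with two rounds of moves.
With more rounds there are further regular equations. The simplest is
\[
\min\big(L_1u,\max(L_2u,\min(L_3u,L_4u))\big)=0,
\]
which involves as many operators as \eqref{eq:22}.
\end{example}

\begin{remark}
Let $v$ be as in Corollary~\ref{cor:game} and let $|v_K-v|\le N/K$. Second
differences at the origin, with step a large multiple of $K^{-1/\gamma}$, show
that $\sup|D^2v_K|\ge cK^{(2-\gamma)/\gamma}$ for large $K$. So the bound on
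second-order derivatives in the approximation theorem of \cite{Kr14} has to
grow like a power of $K$, even when there are two actions per player.
\end{remark}

\begin{remark}
The Isaacs condition does not restore smoothness. Let the second player choose
among the four maps $\pi:\{1,2\}\to\{1,2\}$, and attach to $(\alpha,\pi)$ the
data of $(\alpha,\pi(\alpha))$. This $2\times4$ game satisfies the Isaacs
condition and has the same equation.
\end{remark}

\begin{remark}
Our dimension is large, and we have not computed it. The number $2-\gamma$ is
exponentially small in $n$. Also, in Theorem~\ref{thm:tree} the operators at
different leaves are chosen freely. The theorem does not decide formulas with
forced repetitions, such as the median of three linear operators.
\end{remark}

\section{Some underlying ideas}\label{sec:ideas}

Nothing in this section is used in the proofs. Let $x$ be an $m\times n$ matrix
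whose columns, under $L_j$, are independent Brownian motions with covariance
$2A_j$. For large $n$ the Gram matrix $G=xx^*$ moves almost deterministically
in the direction $A_j$, and \eqref{eq:22} becomes a first-order equation in
$G$. Under suitable sign conditions on $\la A_i,P_j\ra$ that equation has the
solution
\[
U=\min\big(\max(q_0,q_2),\max(q_1,q_3)\big),\qquad q_j=\la P_j,G\ra,
\]
which is homogeneous of degree two in $x$. The optimal process is attracted to
one of the four rays through the $A_j$, and near the $j$th ray $U=q_j$.

For finite $n$ the process occasionally leaves the region where $U=q_0$. Either
$q_2$ rises above $q_0$, or both $q_1$ and $q_3$ fall below it. Each exit has a
most likely Gram matrix $G^\pm$, obtained by exponential tilting. If the two
exits are comparably rare, the requirement that $Du(x_t)$ be a martingale leads
to
\[
(2-\gamma)P_0=\text{rate}_+\cdot(P_2-P_0)G^+A_0^{-1}
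+\text{rate}_-\cdot\big(\tfrac12(P_1+P_3)-P_0\big)G^-A_0^{-1}
\]
and to three similar equations. For diagonal matrices they describe a Markov
chain, and the maximum principle gives $\gamma\ge2$. For noncommuting matrices
this obstruction disappears, and we shall find a solution with $\gamma<2$.

We never compute the rates. They depend on the matrices so sensitively that they
can be given any prescribed values by a fixed point argument. For this it is
enough to know their signs and their exponential order.

\section{A system of matrix equations}\label{sec:matrix}

Put $s_+=1/32$ and $s_-=1$. Given $A_j,P_j\in\bS_m$, $j\in\bZ_4$, set
\begin{gather*}
D_j^+=P_{j+2}-P_j,\qquad D_j^-=\tfrac12(P_{j+1}+P_{j+3})-P_j,\\
g_j^\pm=(I\mp s_\pm A_jD_j^\pm)^{-1},\qquad
G_j^\pm=g_j^\pm A_j,\qquad \Phi_j^\pm=D_j^\pm g_j^\pm .
\end{gather*}
We call $(A_j,P_j)$ a \emph{system} of size $m$ if all $A_j$ are positive
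definite and all $g_j^\pm$ exist and have positive eigenvalues. Then, with the
index omitted, $G^\pm=(A^{-1}\mp s_\pm D^\pm)^{-1}>0$, the matrices $\Phi^\pm$
are symmetric, and
\begin{equation}\label{eq:id}
\begin{gathered}
G^\pm-A=\pm s_\pm AD^\pm G^\pm=\pm s_\pm A\Phi^\pm A,\\
\la A,\Phi^\pm\ra=\la G^\pm,D^\pm\ra=\pm s_\pm^{-1}\tr(g^\pm-I).
\end{gathered}
\end{equation}
For two constants $a_\pm>0$, to be chosen, define the \emph{defects}
\[
E_j=P_j-a_+\Phi_j^+-a_-\Phi_j^- .
\]
Let $\cD$ be the group of the eight permutations of $\bZ_4$ preserving the
partition $\{\{0,2\},\{1,3\}\}$.

\begin{theorem}\label{thm:matrix}
There exist $m$, constants $a_\pm>0$, and a finite group $\cG\subset O(m)$
acting on $\bZ_4$ through a homomorphism onto $\cD$, for which the following
holds. Let $\cG_0$ be the stabilizer of $0$, and let $\cE$ be the space of
traceless $\cG_0$-invariant elements of $\bS_m$. There is a family of systems
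of size $m$, depending continuously on $(E,t)$ in a neighborhood of zero in
$\cE\times\bR$, such that

{\rm(a)} $OA_jO^*=A_{Oj}$ and $OP_jO^*=P_{Oj}$ for $O\in\cG$;

{\rm(b)} $\la A_0,P_0\ra=\la G_0^\pm,D_0^\pm\ra=0$ and
$\log\det G_0^+-\log\det G_0^-=t$;

{\rm(c)} the traceless part of $E_0$ is $E$;

{\rm(d)} $\Phi_0^+,\Phi_0^-$ are linearly independent, and $\sum_jP_j$ is
indefinite.
\end{theorem}

We need some terminology. A system is \emph{balanced} if all $E_j$ vanish. It
is \emph{regular} if, for each $j$, the derivative of $E_j$ with respect to
$A_j$,
\[
B\mapsto a_-s_-\Phi_j^-B\Phi_j^--a_+s_+\Phi_j^+B\Phi_j^+,
\]
is invertible on $\bS_m$. If $\Phi_j^-$ is invertible, we call the eigenvalues
of $(\Phi_j^-)^{-1}\Phi_j^+$ the \emph{multipliers} of $j$. The derivative is
invertible if no product of two multipliers of $j$, possibly equal ones, is
$32a_-/a_+$. The \emph{charge} of a system is the vector
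\[
\sum_j\big(\tr(g_j^+-I),\ \tr(g_j^--I),\ \log\det g_j^+-\log\det g_j^-\big)
\in\bR^3 .
\]
It is additive under direct sums.

The equations $E_0=E_2=0$ involve $P_1,P_3$ only through $Q=(P_1+P_3)/2$. A
solution $(A_0,P_0,A_2,P_2,Q)$ of these two equations with the above positivity
properties will be called a \emph{half} with \emph{input} $Q$ and \emph{output}
$(P_0+P_2)/2$. Two halves, the input of each being the output of the other,
form a balanced system. Direct sums of halves are halves. The change of
coordinates $P\mapsto C^*PC$, $A\mapsto C^{-1}A(C^*)^{-1}$ preserves halves,
multipliers, and the eigenvalues of $g^\pm$.

Our halves of size two will have $Q=\diag(Z_1+Y_1,Z_2+Y_2)$ and
\[
P_0=\mat{Z_1}11{Z_2},\qquad D_0^+=\mat0{-2}{-2}0,\qquad
D_0^-=\mat{Y_1}{-1}{-1}{Y_2},
\]
with $A_2,P_2$ obtained from $A_0,P_0$ by reversing the signs of the
off-diagonal entries. The output is $\diag(Z_1,Z_2)$, and by symmetry only the
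index $0$ has to be considered. Given $A_0,Y_1,Y_2$, the diagonal entries of
the equation $E_0=0$ define $Z_1,Z_2$, and one equation remains:
\begin{equation}\label{eq:off}
a_+\Phi^+_{12}+a_-\Phi^-_{12}=1 .
\end{equation}

\begin{lemma}\label{lem:neg}
There are $(a_+,a_-)$ arbitrarily close to $(4,1)$ for which there exists a
regular balanced system of size three such that all components of the charge
are negative, all $P_j$ are negative definite, and $\Phi_0^+,\Phi_0^-$ are
linearly independent.
\end{lemma}

\begin{proof}
Let $\eta\ge0$ be small. \emph{Half I} has size two, with
\[
Y_1=0,\qquad Y_2=2+\eta,\qquad A_0=\mat{8+\eta^2}888 .
\]
For $\eta=0$ the eigenvalues of $g^+$ are $1,1/2$, those of $g^-$ are $1,1$,
and
\[
\Phi^+=\frac12\mat1{-3}{-3}1,\qquad \Phi^-=\mat{-8}77{-6},
\]
so that the multipliers are $-7\pm\sqrt{47}$.

\emph{Half II} has size one, input $Z_2$, $P_0=P_2=Z_2+Y_2$, and
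$A_0=A_2=\eta^2$, where $Y_2,Z_2$ are taken from half I. For it $g^+=1$,
$\Phi^+=0$, $g^-=(1-\eta^2Y_2)^{-1}$, the multiplier is $0$, and the equation
is
\begin{equation}\label{eq:cap}
Z_2+Y_2=-a_-Y_2(1-\eta^2Y_2)^{-1}.
\end{equation}

Equations \eqref{eq:off} and \eqref{eq:cap} are linear in $a_\pm$. For $\eta=0$
they read
\[
-\tfrac32a_++7a_-=1,\qquad \tfrac12a_+-4a_-=-2,
\]
and their unique solution is $(4,1)$, which gives $Z_1=-6$, $Z_2=-4$. For small
$\eta>0$ we define $a_\pm$ by these two equations. The positivity requirements
then hold for both halves.

The direct sum of I and II has input $\diag(Z_1,Z_2+Y_2,Z_2)$ and output
$\diag(Z_1,Z_2,Z_2+Y_2)$. Together with its copy in which the last two
coordinates are interchanged, it forms a balanced system. Products of
multipliers are close to $0$, $2$, or $96\pm14\sqrt{47}$, while $32a_-/a_+$ is
close to $8$. Hence the system is regular. In half I we have
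$\tr A_0D^-=8\eta$ and $\det A_0D^-=-8\eta^2$, whence
$\tr g^-=(2+8\eta)/(1+8\eta-8\eta^2)$. So the charge is
\[
4\big(-\tfrac12+O(\eta),\ -8\eta+O(\eta^2),\ -\log2+O(\eta)\big).
\]
The other assertions are seen from the values at $\eta=0$.
\end{proof}

Fix a small $\eta>0$ and the corresponding $a_\pm$ and halves I, II. The next
system is designed to cancel the charge of many copies of the preceding one.

\begin{lemma}\label{lem:pos}
For large $R,T$ and small $\nu>0$ there is a regular balanced system of size
three, depending smoothly on $(R,T,\nu)$, with $(P_j)_{11}>0$ for all $j$ and
with charge
\begin{equation}\label{eq:charge}
\Big(R+\omega_1,\ \omega_0T+\omega_2,\ 2\log\frac R{\nu T}+\omega_3\Big).
\end{equation}
Here the $\omega_i$ are smooth functions of $(1/R,1/T,\nu)$ near the origin,
and $\omega_0(0)>0$.
\end{lemma}

\begin{proof}
\emph{Half III} has size two. We mark its $Y_i,Z_i$ with primes and write
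$s=s_+$. For unknown $h>1$ and $w\in\bR$ put
\[
Y_1'=Y_2'=-h,\qquad \Phi^-=\mat{-2h}ww{-T},\qquad
A_0=(\Phi^-)^{-1}-(D^-)^{-1};
\]
the last formula is equivalent to the definition of $\Phi^-$. The matrix $A_0$
is smooth in $1/T$, and for $1/T=0$
\begin{gather*}
A_0=\frac1{h^2-1}\mat h{-1}{-1}h-\diag\Big(\frac1{2h},0\Big),\qquad
\det A_0=\frac1{2(h^2-1)},\\
\det(I-sA_0D^+)=\frac{h^2-1-4s-2s^2}{h^2-1},\qquad
\Phi^+_{11}=\frac{4sh}{h^2-1-4s-2s^2}.
\end{gather*}
We impose \eqref{eq:off} and the equation $Z_1'-h=\nu Z_1'$, where
$Z_1'=a_+\Phi_{11}^+-2a_-h$. For $1/T=\nu=0$ the latter does not involve $w$
and has the simple root given by
\[
h^2=1+4s+2s^2+4sa_+/(1+2a_-).
\]
Then \eqref{eq:off} determines $w$. The implicit function theorem yields $h,w$
as smooth functions of $(1/T,\nu)$ near zero.

We have $A_0>0$. The eigenvalues of $g^-=(D^-)^{-1}\Phi^-$ are positive because
both factors are negative definite. Those of $g^+$ are positive because
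$A_0D^+$ has a negative eigenvalue and $\det(I-sA_0D^+)>0$. The output
$\diag(Z_1',Z_2')$ has $Z_1'>0$ and $Z_2'=a_+\Phi_{22}^+-a_-T<0$. The input is
$\diag(\nu Z_1',\varrho Z_2')$, where $\varrho=1-h/Z_2'$ is smooth in
$(1/T,\nu)$ and equals $1$ when $1/T=0$. The matrix $g^+$ is smooth in
$(1/T,\nu)$, and
\begin{equation}\label{eq:III}
\tr g^-=\frac{hT+2h^2+2w}{h^2-1},\qquad \det g^-=\frac{2hT-w^2}{h^2-1}.
\end{equation}
As $(1/T,\nu)\to0$, the multipliers tend to $0$ and to $-(1+2a_-)/(2a_+)$,
which is close to $-3/8$.

\emph{Half IV} has size one. For unknown $p,b>0$ put
\[
P_0=Rp,\quad P_2=Rp+1,\quad Q=(Rp+\tfrac12)/\nu,\quad
A_0=(1-1/R)/s,\quad A_2=b/R .
\]
For $j=0,2$ we have $1/D_j^-=\nu e_j/R$, where $e_j$ is smooth in $(1/R,\nu,p)$
and equals $1/p$ when $1/R=\nu=0$. The equations $E_0=E_2=0$, divided by $R$,
are
\[
p=a_++\frac{a_-/R}{A_0+\nu e_0/R},\qquad
p+\frac1R=-\frac{a_+/R}{1+sb/R}+\frac{a_-}{b+\nu e_2}.
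\]
For $1/R=\nu=0$ they become $p=a_+$, $p=a_-/b$. So they define $p,b$ as smooth
positive functions of $(1/R,\nu)$. The input is positive, the output is $\nu$
times the input, and
\begin{equation}\label{eq:IV}
g_0^+=R,\quad g_2^+=\frac1{1+sb/R},\quad
g_0^-=\frac\nu R\cdot\frac{e_0}{A_0+\nu e_0/R},\quad
g_2^-=\nu\,\frac{e_2}{b+\nu e_2}.
\end{equation}
The multiplier of the index $0$ tends to $+\infty$, and that of the index $2$
tends to $0$.

Let I$'$ be the half with the same $P_0,P_2$ as I and with input
$\diag(Z_1/\varrho,Z_2+Y_2)$. Since I is regular, the corresponding $A_0$
exists for $\varrho$ near $1$ and is smooth in $\varrho$. After the coordinates
in III and IV are rescaled, the sum $\mathrm{IV}\oplus\mathrm I'$ has
\[
\text{input }\diag(1,Z_1/\varrho,Z_2+Y_2),\qquad
\text{output }\diag(\nu,Z_1,Z_2),
\]
and for $\mathrm{III}\oplus\mathrm{II}$ these two matrices change places. Thus
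we have a balanced system with $(P_j)_{11}>0$. The limits of the multipliers
found above show that it is regular. Formula \eqref{eq:charge} follows from
\eqref{eq:III} and \eqref{eq:IV}, with $\omega_0=2h/(h^2-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
In Lemma~\ref{lem:pos} take $(R,T,\nu)=(k\xi_1,k\xi_2,e^{-k\xi_3})$, where $k$
is an integer and $\xi\in(0,\infty)^3$. As $k\to\infty$, the charge divided by
$k$ tends to $(\xi_1,\omega_0(0)\xi_2,2\xi_3)$ locally in $C^1$. Add $k$ copies
of the system of Lemma~\ref{lem:neg}, whose charge has negative components. By
the inverse function theorem, for a large $k$, which we fix, the total charge
vanishes at some $\xi^0$ and has invertible derivative there.

Now keep the matrices $P_j(\xi)$ of this direct sum, but let the $A_j$ vary
among block diagonal matrices with $3\times3$ blocks. The defects are block
diagonal too. By regularity of the blocks and the choice of $\xi^0$, the map
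\begin{equation}\label{eq:diffeo}
(\xi,A_0,\dots,A_3)\mapsto(\text{charge},E_0,\dots,E_3)
\end{equation}
is a local diffeomorphism onto a neighborhood of zero.

Next we symmetrize. Put $\tilde A_j=\bigoplus_{\pi\in\cD}A_{\pi(j)}$ and
$\tilde P_j=\bigoplus_{\pi\in\cD}P_{\pi(j)}$, so that $m=24(k+1)$. Let $\cG$ be
generated by the changes of sign of the three-dimensional summands and by the
permutations of the eight large summands given by right translations of $\cD$.
Then (a) holds for the new system. A symmetric matrix is $\cG_0$-invariant if
and only if it has the form $\bigoplus_\pi B_{\pi(0)}$ with block diagonal
$B_0,\dots,B_3$. We have $\tilde E_0=\bigoplus_\pi E_{\pi(0)}$, and the vector
\[
\big(\tr(\tilde g_0^+-I),\ \tr(\tilde g_0^--I),\
\log\det\tilde g_0^+-\log\det\tilde g_0^-\big)
\]
is twice the charge in \eqref{eq:diffeo}. So this vector and $\tilde E_0$ are
local coordinates. As $\tr\tilde A_0>0$, we may replace $\tilde E_0$ in these
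coordinates by its traceless part and the number $\la\tilde A_0,\tilde E_0\ra$.
Give the vector the value $(0,0,t)$, the traceless part the value $E$, and the
number the value $0$. By \eqref{eq:id} we get (b) and (c). Assertion (d)
follows from the two lemmas.
\end{proof}

\section{Functions of the Gram matrix}\label{sec:gram}

We use the family of Theorem~\ref{thm:matrix} and drop the index $0$ from
$A,P,D^\pm,G^\pm,\Phi^\pm$. By \eqref{eq:id} and (b),
$\la A,D^\pm\ra=\mp s_\pm\tr(AD^\pm G^\pm D^\pm)$, and these traces are
positive. By (a), $\la A,P_1\ra=\la A,P_3\ra$. Hence
\begin{equation}\label{eq:signs}
\la A_j,P_{j+2}\ra<\la A_j,P_j\ra=0<\la A_j,P_{j\pm1}\ra .
\end{equation}

\subsection*{Exits and parameters}
Introduce
\begin{gather*}
\rho(G)=\la A^{-1},G\ra/m,\qquad
\Gamma=\{G\in\bS_m:G\ge0,\ \rho(G)=1\},\\
\Gamma^\pm=\{G\in\Gamma:\pm\la D^\pm,G\ra\ge0\},\qquad
\Omega=\Gamma\setminus(\Gamma^+\cup\Gamma^-),
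\end{gather*}
and $J(G)=-\frac12\log\det(A^{-1}G)$. On $\Gamma$ we have $J\ge0$, with
equality only at $A$. By (b) and \eqref{eq:id}, $G^\pm\in\Gamma^\pm$. If
$G\in\Gamma^\pm$, then $\la(G^\pm)^{-1},G\ra\le m$. The inequality of
arithmetic and geometric means therefore shows that
\begin{equation}\label{eq:min}
G^\pm\ \text{is the only minimum point of $J$ on }\Gamma^\pm.
\end{equation}
Put $J^\pm=J(G^\pm)$. Our parameter will be
\[
y=(E,t_+,t_-)\in\cY=\{E\in\cE:|E|\le r\}\times[-r,r]^2,
\]
to which we attach the system with parameters $E$ and $t=2(t_--t_+)$. By (b) we
can define
\[
J_*=J^+-t_+=J^--t_-,\qquad \varepsilon=e^{-nJ_*},\qquad \gamma=2-\varepsilon .
\]
By (d) and \eqref{eq:id} the matrices $A,G^+,G^-$ are distinct. For $y=0$ we
have $J^+=J^->0$, and \eqref{eq:min} gives $G^\pm\notin\Gamma^\mp$. Also, by
(a) and (d), there are $\cG$-invariant matrices $A_\pm>0$ such that for $y=0$
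\begin{equation}\label{eq:signs2}
\la A_-,P_j\ra<0<\la A_+,P_j\ra\qquad\text{for all }j.
\end{equation}
It suffices to add a small multiple of $I$ to the positive and negative parts
of $\sum_jP_j$. We fix $A_\pm$ and then fix $r>0$ so small that
\eqref{eq:signs2}, $J_*>0$, and $G^\pm\notin\Gamma^\mp$ hold throughout $\cY$.

In this section and the next, $n$ is sufficiently large, and $N,c$ denote
positive constants independent of $n$ and $y$. All estimates are uniform in
$y$, which ranges over a compact set.

\subsection*{The operators}
Identify $\bR^d$, $d=mn$, with the $m\times n$ matrices $x$, and put
\[
G=xx^*,\qquad q_B=\la B,G\ra,\qquad q_j=q_{P_j},\qquad
L_B=\sum_{i\le n}\sum_{k,l\le m}B_{kl}
\frac{\partial^2}{\partial x_{ki}\partial x_{li}} .
\]
Functions and sets invariant under $x\mapsto xO'$, $O'\in O(n)$, are identified
with functions and sets in the variable $G$. For such functions
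\begin{equation}\label{eq:gram}
L_B\,w(G)=2n\la B,Dw\ra+\cA_Bw,
\end{equation}
where $\cA_B$ is the pure second-order operator on $\bS_m$ with symbol
$4\tr(\xi B\xi G)$, $\xi\in\bS_m$. It does not depend on $n$, and it is
elliptic when $B>0$ and $G>0$.

Let $L_j=L_{A_j}$ and $L_\pm=L_{A_\pm}$, and let $F_0[u]$ be the left-hand side
of \eqref{eq:22}. We fix any operator $F$ obtained from $F_0$ by finitely many
operations $\min(\,\cdot\,,L_+u)$ and $\max(\,\cdot\,,L_-u)$, possibly none. It
commutes with the maps $x\mapsto OxO'$, $O\in\cG$, $O'\in O(n)$. Functions
preserved by these maps are called \emph{invariant}. For every $j$,
\begin{equation}\label{eq:sandwich}
\min(L_ju,L_{j+1}u,L_+u)\le F[u]\le\max(L_ju,L_{j+2}u,L_-u).
\end{equation}
By \eqref{eq:signs}, \eqref{eq:signs2}, and \eqref{eq:gram}, for bounded $G$
\begin{equation}\label{eq:lin}
F[q_0+w]=L_0(q_0+w)=L_0w\qquad\text{if }\ |D_Gw|+n^{-1}|D_G^2w|\le c .
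\end{equation}

\begin{lemma}\label{lem:flat}
For every compact set $K$ of positive definite matrices there is $\eta_0>0$
with the following property. Let $G_0\in K$, and let $u=u(G)$ solve $F[u]=0$
for $|G-G_0|<2/n$. Suppose that one of the functions $\pm(u-q_0)$ is at least
$-\eta_0/n$ in this ball and at most $\eta_0/n$ at $G_0$. Then $L_0u=0$ near
$G_0$.
\end{lemma}

\begin{proof}
Put $W(Z)=n(u-q_0)(G_0+Z/n)$ for $Z\in\bS_m$, $|Z|<2$. Test functions of $G$
are test functions of $x$. Dividing the equation by $n$ and using
\eqref{eq:gram}, we see that $W$ is a viscosity solution of an equation
$\tilde F(D^2W,DW,Z)=0$ in a space of fixed dimension. The operator $\tilde F$
is uniformly elliptic and Lipschitz in $DW$, with constants independent of $n$.
By \eqref{eq:lin}, for $|DW|+|D^2W|\le c$ it is a homogeneous linear operator
with uniformly smooth coefficients. The Krylov--Safonov Harnack inequality
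gives $|W|\le N\eta_0$ in $B_1$.

Now we use Savin's theorem \cite[Theorem 1.1]{Sa}. It concerns an elliptic
operator which vanishes on the zero function and is uniformly elliptic and
bounded in $C^2$ in a $c$-neighborhood of the jets of this function. It states
that any solution with sufficiently small supremum norm in $B_1$ has $C^2$-norm
at most $c$ in $B_{1/2}$, the smallness depending only on these data. Thus
\eqref{eq:lin} applies to $w=u-q_0$ near $G_0$ if $\eta_0$ is small.
\end{proof}

\subsection*{Barriers}
Let $\Sigma=\{x:xx^*\in\Gamma\}$. Let $C_0(a)$ be the cone
$\{x\ne0:|G/\rho(G)-A|<a\}$, and let $C_j(a)$ be its image under any element of
$\cG$ taking $0$ to $j$. The same rule defines $\psi_j,\chi_j,\phi_j$ below. By
\eqref{eq:signs}, $A\in\Omega$, and the rays through $A_1,A_2,A_3$ miss
$\bar\Omega$. Fix $r_1>0$ such that, on $\Gamma$, the closure of $C_0(3r_1)$
lies in $\Omega\cap\{G>0\}$ and the closures of the other $C_j(3r_1)$ miss
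$\bar\Omega$. Then fix $J_1>0$ and $r_0\in(0,r_1/8)$ such that on $\Gamma$
\begin{equation}\label{eq:J1}
J\ge J_1\ \text{ if }|G-A|\ge r_1,\qquad
J\le J_1/2\ \text{ if }|G-A|\le4r_0 .
\end{equation}
Put $\psi_0=|G-\rho A|^2/\rho+r_0^2\rho/2$. Then
$\la A,D\psi_0\ra=r_0^2/2-|G/\rho-A|^2$, and so
\begin{equation}\label{eq:psi}
L_j\psi_j\le-cn\qquad\text{outside }C_j(r_0).
\end{equation}
Finally, let $U=\min(\max(q_0,q_2),\max(q_1,q_3))$.

\begin{lemma}\label{lem:bar}
Let $\delta=e^{-\kappa n}$, where $\kappa>0$ is a sufficiently small constant.
There are continuous invariant functions $u^-\le u^+$, homogeneous of degree
$\gamma$, with the following properties.

{\rm(i)} In the viscosity sense, $\pm F[u^\pm]\le Nn|x|^{-\varepsilon}$ for
$x\ne0$, and $\pm F[u^\pm]\le0$ at all $x\ne0$ outside $\bigcup_jC_j(r_0)$.

{\rm(ii)} $u^-+c\delta\le q_0\le u^+-c\delta$ on $\Sigma\cap C_0(3r_0)$.

{\rm(iii)} Let $u^-\le u\le u^+$ and $\theta>0$. On $\{1/2\le\rho\le2\}$ we
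have $|u-U|\le N/n$ and, with $c=c(\theta)$,
\[
u\le q_0+e^{-cn}\ \text{ if }q_2\le q_0-\theta,\qquad
u\ge q_0-e^{-cn}\ \text{ if }\max(q_1,q_3)\ge q_0+\theta .
\]
\end{lemma}

\begin{proof}
We require $\kappa\le\min_\cY J_*/2$, so that $\varepsilon\le\delta^2$. For a
large constant $\Lambda$ put $\tau=\Lambda|x|^2/n$,
$S(f,g)=\tau\log(e^{f/\tau}+e^{g/\tau})$, and $f_j^\pm=q_j\pm\delta\psi_j$.
Define
\[
u^+=|x|^{-\varepsilon}\min_jS(f_j^+,f_{j+2}^+),\qquad
u^-=|x|^{-\varepsilon}\max_j\big[-S(-f_j^-,-f_{j+1}^-)\big].
\]
Observe that $0\le S(f,g)-\max(f,g)\le\tau e^{-|f-g|/\tau}$ and that
$U=\max_j\min(q_j,q_{j+1})$. This gives $u^-\le|x|^{-\varepsilon}U\le u^+$,
(ii), and (iii).

Let $f=f_0^+$, $g=f_2^+$, and $p=e^{g/\tau}/(e^{f/\tau}+e^{g/\tau})$. For any
linear operator $L=\la a,D^2\ra$,
\begin{equation}\label{eq:LS}
LS=(1-p)Lf+pLg+\mathsf H(p)L\tau
+\tau p(1-p)\big|a^{1/2}D\big((g-f)/\tau\big)\big|^2,
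\end{equation}
where $\mathsf H(p)=-p\log p-(1-p)\log(1-p)$. Let $|x|=1$ and
$x\notin C_0(r_0)$. By \eqref{eq:signs} and \eqref{eq:psi},
\[
L_0S\le-cn\delta(1-p)-cnp+N\Lambda\mathsf H(p)+Nnp/\Lambda ,
\]
with $c,N$ independent of $\Lambda$ and $\kappa$. Take $\Lambda\ge4N/c$, and
use the inequality $\mathsf H(p)\le Tp+e^{-T}$ with $T=cn/(4N\Lambda)$. If
$\kappa\le c/(4N\Lambda)$, we get $L_0S\le-cn\delta/2$. In the same way
$L_2S\le-cn\delta/2$ outside $C_2(r_0)$. By \eqref{eq:signs2} and
\eqref{eq:LS}, $L_-S\le-cn$ everywhere if $\Lambda$ is large. All three
expressions are at most $Nn$ everywhere.

The factor $|x|^{-\varepsilon}$ changes these expressions by at most
$Nn\varepsilon\le Nn\delta^2$. By \eqref{eq:sandwich}, both functions in the
definition of $u^+$ satisfy (i), and hence so does their minimum. For $u^-$
argue in the same way with $f=-f_j^-$, $g=-f_{j+1}^-$ and the operators
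$L_j,L_{j+1},L_+$.
\end{proof}

We fix $\kappa$ as in the lemma and such that $\kappa\le J_1/10$.

\subsection*{Linear theory}
In the coordinates $A^{-1/2}x$ the operator $L_0$ is the Laplacian and $\Sigma$
is the sphere of radius $\sqrt m$. Let $\mu$ be the uniform probability measure
on this sphere, and let $(\,\cdot\,,\cdot\,)$ denote the scalar product of
$L_2(\mu)$ and the corresponding pairing with distributions. By Wishart's
formula, the image of $\mu$ on $\Gamma$ has density proportional to
$(\det G)^{(n-m-1)/2}$. Thus this density equals
\begin{equation}\label{eq:dens}
k_ne^{-(n-m-1)J(G)},\qquad N^{-1}\le k_n\le n^N.
\end{equation}

On functions homogeneous of degree $\gamma$, restricted to $\Sigma$, the
operator $L_0$ acts as the symmetric operator
$\cL=\Delta_\Sigma+\gamma(\gamma+d-2)/m$. For functions on $\Gamma$, by
\eqref{eq:gram},
\begin{equation}\label{eq:drift}
\cL w=2n\la A-G,Dw\ra+\gamma nw+\cA w,
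\end{equation}
where $\cA$ is of second order, is elliptic for $G>0$, and has coefficients
which are smooth uniformly in $n$. On spherical harmonics of degree $k$ the
operator $\cL$ is multiplication by $(\gamma-k)(\gamma+k+d-2)/m$. For $k=2$
this number is $-\varepsilon'$, where
$\varepsilon'=\varepsilon(d+2-\varepsilon)/m$.

Let $\Pi$ be the projection onto the harmonics of degree two. Those which are
functions of $G$ are the $q_B$ with $\la A,B\ra=0$. For such $B$ and $B'$,
\begin{equation}\label{eq:quad}
(q_B,q_{B'})=\frac{2m}{d+2}\tr(ABAB'),\qquad
q_B(G^\pm)=\pm s_\pm\tr(ABA\Phi^\pm).
\end{equation}
The first formula comes from the fourth moments of $\mu$, and the second from
\eqref{eq:id}.

Fix a smooth function $\omega:\bR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. On $\Gamma$ put $\zeta=\omega(|G-A|/r_1)$ and
$\chi_0=\omega(|G-A|/r_0)$, and extend $\chi_0$ with homogeneity zero. For a
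continuous invariant function $v$, homogeneous of degree $\gamma$, define a
distribution $h$ on $\Sigma$, a function $\phi_0$, and a $\cG_0$-invariant
matrix $X$ with $\la A,X\ra=0$ by
\begin{equation}\label{eq:hX}
h=(1-\zeta)\cL v,\qquad \phi_0=q_0+\cL^{-1}(1-\Pi)h,\qquad
\Pi h=-\varepsilon'q_X .
\end{equation}
We extend $\phi_0$ with homogeneity $\gamma$. Note that
\begin{equation}\label{eq:Lphi}
\cL\phi_0=h+\varepsilon'q_{X-P}.
\end{equation}

\begin{lemma}\label{lem:phi}
If $|v|\le N$ on $\Sigma$, then the norm of $\phi_0-q_0$ in
$C^2(\{G\in\Gamma:|G-A|\le3r_0\})$ is at most $\delta^2$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L_2(\mu)$. By \eqref{eq:J1} and
\eqref{eq:dens}, for smooth $\varphi$ on $\Sigma$,
\[
|(h,\varphi)|=\big|\big(v,\cL((1-\zeta)\varphi)\big)\big|
\le n^Ne^{-nJ_1/2}\big(\|\varphi\|+\|\Delta_\Sigma\varphi\|\big).
\]
The last factor is at most $N\|\cL\varphi\|$ if $\Pi\varphi=0$, as one sees
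from the eigenvalues. It is at most $Nn\|\varphi\|$ if $\Pi\varphi=\varphi$.
Hence
\[
\|\phi_0-q_0\|+\varepsilon'|X|\le n^Ne^{-nJ_1/2}.
\]
By \eqref{eq:J1} and \eqref{eq:dens} again, the $L_2$-norm of $\phi_0-q_0$ over
$\{|G-A|\le4r_0\}$ with respect to Lebesgue measure on $\Gamma$ is at most
$n^Ne^{-nJ_1/4}$. On this set $\cL(\phi_0-q_0)=\varepsilon'q_X$. Interior
estimates for \eqref{eq:drift} in balls of radius $1/n$ bound the $C^2$-norm in
question by $n^Ne^{-nJ_1/4}\le\delta^2$.
\end{proof}

\section{Proof of Theorems \ref{thm:22} and \ref{thm:tree}\textup{(ii)}}
\label{sec:sing}

\subsection*{A fixed point}
Put $\lambda=n^2/\delta$. For continuous $f$, homogeneous of degree $\gamma$,
consider the equation
\begin{equation}\label{eq:res}
F[u]=\lambda|x|^{-2}(u-f)\qquad\text{in }\bR^d\setminus\{0\}.
\end{equation}
The difference $w$ of a subsolution and a supersolution satisfies
$\max_LLw\ge\lambda|x|^{-2}w$, where $L$ runs through our six operators (see
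\cite{CIL}). Since $L|x|^\gamma\le Nn|x|^{\gamma-2}$, the ratio $w/|x|^\gamma$
cannot attain a positive maximum. So comparison holds for sub- and
supersolutions homogeneous of degree $\gamma$. Perron's method, with multiples
of $|x|^\gamma$ as barriers, gives a unique such solution $u$, and $u$ is
invariant if $f$ is.

Let $\cB$ be a closed ball in the space of continuous invariant functions on
$\{|x|=1\}$, centered at zero, which contains all $u^\pm$ and whose radius does
not depend on $n$. We define a map $(v,y)\mapsto(u,y')$ on $\cB\times\cY$.
Extend $v$ with homogeneity $\gamma=\gamma(y)$, take $\phi_0$ and $X$ from
\eqref{eq:hX}, and let $u$ solve \eqref{eq:res} with
\[
f=\Big(1-\sum_j\chi_j\Big)\max\big(u^-,\min(v,u^+)\big)+\sum_j\chi_j\phi_j .
\]
By Lemmas~\ref{lem:bar}(ii) and~\ref{lem:phi}, $u^-\le f\le u^+$, and in the
cones $C_j(r_0)$ both gaps are at least $c\delta|x|^\gamma$. By
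Lemma~\ref{lem:bar}(i) and the choice of $\lambda$, the functions $u^+$ and
$u^-$ are a supersolution and a subsolution of \eqref{eq:res}. Hence
$u^-\le u\le u^+$, and $u\in\cB$.

Next write
\[
X=b_+\Phi^++b_-\Phi^-+X^\perp,\qquad \la X^\perp,\Phi^\pm\ra=0 .
\]
Let $t_\pm'$ be the point of $[-r,r]$ nearest to $t_\pm+b_\pm-a_\pm$. Let $E'$
be the point of $\{E\in\cE:|E|\le r\}$ nearest to the traceless part of
$X^\perp$. Put $y'=(E',t_+',t_-')$.

For fixed $n$ the data $X$ and $\chi_0\phi_0$ depend continuously on $(v,y)$.
By interior H\"older estimates, stability, and uniqueness for \eqref{eq:res},
our map is continuous and has relatively compact range. By Schauder's theorem
it has a fixed point, which from now on we denote by $(u,y)$. Thus $v=u$ in
\eqref{eq:hX}, $u^-\le u\le u^+$, and
\begin{equation}\label{eq:pen}
F[u]=\lambda|x|^{-2}\sum_j\chi_j(u-\phi_j).
\end{equation}
We are going to show that the right-hand side vanishes.

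By Lemmas~\ref{lem:bar}(iii) and~\ref{lem:flat}, for every fixed $\theta>0$ and
large $n$,
\begin{equation}\label{eq:harm}
\cL u=0\quad\text{on}\quad
\big\{\la D^+,G\ra<-\theta,\ \la D^-,G\ra>\theta,\ J<1/\theta,\
|G-A|>\tfrac52r_0\big\}.
\end{equation}
The next lemma is the central step. It says that only the two exit points
contribute to $X$, and that each contributes with a definite sign.

\begin{lemma}\label{lem:flux}
For every sufficiently small $\eta>0$ there are positive numbers
$\bar b_\pm=e^{-nt_\pm+o(n)}$ such that for large $n$
\[
|b_+-\bar b_+|+|b_--\bar b_-|+|X^\perp|\le N\eta(\bar b_++\bar b_-),
\]
where $N$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
It suffices to argue along a sequence $n\to\infty$ for which $y$ converges. In
this proof $c$ may depend on $\eta$, and $B$ denotes a matrix with
$\la A,B\ra=0$ and $|B|\le1$.

\emph{Step 1: localization.} If $\varphi$ is a function on $\Gamma$ with
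$C^2$-norm bounded independently of $n$, then
$|(h,\varphi)|\le Nn\,\mu(\supp\varphi)$. By \eqref{eq:harm} and the definition
of $\zeta$, we may first cut $\varphi$ off on any fixed compact subset of
$\Omega\cap\{G>0\}$. Hence \eqref{eq:dens} gives, for any bounded $J_0$,
\begin{equation}\label{eq:loc}
|(h,\varphi)|\le e^{-nJ_0+o(n)}\qquad
\text{if }J\ge J_0\text{ on }\supp\varphi\setminus\Omega .
\end{equation}
Put $\omega_\pm=\omega(|G-G^\pm|/\eta)$. By \eqref{eq:loc} and \eqref{eq:min},
\begin{equation}\label{eq:far}
\big|\big(h,(1-\omega_+-\omega_-)q_B\big)\big|\le e^{-n(\min(J^+,J^-)+c)} .
\end{equation}

\emph{Step 2: the sign.} Fix one of the two signs, and put
\[
V=\{G\in\Gamma:|G-G^\pm|<3\eta\},\qquad w=\pm(u-q_0),\qquad
\ell=\pm q_{\Phi^\pm}.
\]
We have $\ell(A)=0$ and, by \eqref{eq:quad}, $\ell(G^\pm)>0$. Let $\eta$ be so
small that $\bar V$ meets neither $\Gamma^\mp$ nor any $C_j(3r_1)$, and that on
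$\bar V$ we have $G>0$, $\ell>0$, and $J\ge J^\pm-J_*/2$. The last inequality
implies
\begin{equation}\label{eq:small}
\varepsilon'\mu(V)\le e^{-n(J^\pm+c)} .
\end{equation}
By Lemma~\ref{lem:bar}(iii), $w\ge-e^{-cn}$ in a fixed neighborhood of $\bar V$
in $\bS_m$. By Lemma~\ref{lem:flat}, therefore, $\cL u=0$ on the part of $V$
where $w<2n^{-2}\ell$. On this part $|\cL w|\le N\varepsilon'$. Also
$\cL\ell=-\varepsilon'\ell$. A minimum of supersolutions is a supersolution,
and so
\[
z=\min(w,n^{-2}\ell)
\]
satisfies $\cL z\le N\varepsilon'$ in all of $V$. Thus
$\Xi=N\varepsilon'-\cL z$ is a nonnegative measure on $V$. Put
$M_\pm=(\Xi,\omega_\pm)$.

We claim that
\begin{equation}\label{eq:near}
\pm(h,\omega_\pm q_B)=-(\Xi,\omega_\pm q_B)+O(e^{-n(J^\pm+c)}).
\end{equation}
In view of \eqref{eq:small}, we only have to estimate
$(w-z,\cL(\omega_\pm q_B))$. Where $|G-G^\pm|<\eta$ we have
$\cL(\omega_\pm q_B)=-\varepsilon'q_B$, and \eqref{eq:small} applies. By
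Lemma~\ref{lem:bar}(iii), the support of $w-z$ lies within $o(1)$ of
$\Gamma^\pm$. By \eqref{eq:min}, $J\ge J^\pm+c$ on the part of this support
where $|G-G^\pm|\ge\eta$. This proves \eqref{eq:near}.

\emph{Step 3: the size.} We show that
\begin{equation}\label{eq:mass}
M_\pm=e^{-nJ^\pm+o(n)}.
\end{equation}
The upper bound follows from \eqref{eq:near}, with $q_B$ proportional to
$\ell$, and from \eqref{eq:loc}. For the lower bound let
\[
W^+=\{q_2>q_0\},\qquad W^-=\{q_1<q_0,\ q_3<q_0\}.
\]
By (a) and (b), all inequalities defining $W^\pm$ become equalities at $G^\pm$.
By \eqref{eq:signs}, the vector field $A-G$ points strictly out of $W^\pm$ on
each face of this set. In particular, $G^\pm+\theta(G^\pm-A)\in W^\pm$ for
small $\theta>0$, and $G^\pm\in\partial W^\pm$.

By Lemma~\ref{lem:bar}(iii), $n^2z\to\ell1_{W^\pm}$ boundedly and almost
everywhere in $V$, where the limit is formed with the limiting value of $y$.
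Since $\la A-G,D\ell\ra+\ell=\ell(A)=0$, formula \eqref{eq:drift} shows that
\[
\tfrac n2\,\Xi\to-\ell\,\la A-G,D1_{W^\pm}\ra
\]
as distributions with respect to Lebesgue measure on $\Gamma$. The limit is a
nonnegative measure which charges every neighborhood of $G^\pm$. By
\eqref{eq:dens}, $M_\pm\ge e^{-n(J^\pm+\theta)}$ for every fixed $\theta>0$ and
large $n$. This proves \eqref{eq:mass}.

\emph{Step 4.} Combining \eqref{eq:far}, \eqref{eq:near}, and \eqref{eq:mass},
and using $\Xi\ge0$, we find that for large $n$
\[
\big|(h,q_B)+M_+q_B(G^+)-M_-q_B(G^-)\big|\le3\eta(M_++M_-).
\]
Now $(h,q_B)=-\varepsilon'(q_X,q_B)$. By \eqref{eq:quad},
$|X-\bar b_+\Phi^+-\bar b_-\Phi^-|\le N\eta(\bar b_++\bar b_-)$ with
\[
\bar b_\pm=\frac{(d+2)s_\pm M_\pm}{2m\varepsilon'}
=e^{-n(J^\pm-J_*)+o(n)}=e^{-nt_\pm+o(n)}.
\]
It remains to recall that $\Phi^+$ and $\Phi^-$ are linearly independent.
\end{proof}

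\begin{lemma}\label{lem:XP}
For large $n$ we have $X=P$.
\end{lemma}

\begin{proof}
Because $y$ is a fixed point, for each sign
\begin{equation}\label{eq:fp}
b_\pm>a_\pm\ \Longrightarrow\ t_\pm=r,\qquad
b_\pm<a_\pm\ \Longrightarrow\ t_\pm=-r .
\end{equation}
Apply Lemma~\ref{lem:flux} with a small fixed $\eta$. Suppose that the larger
of $\bar b_\pm$, say $\bar b_+$, exceeds $2(a_++a_-)$. Then $b_+>a_+$, so
$t_+=r$ and $\bar b_+=e^{-nr+o(n)}$, a contradiction. Hence both $\bar b_\pm$
are bounded, and
\[
|b_\pm-\bar b_\pm|+|X^\perp|\le N\eta<\tfrac12\min(r,a_+,a_-).
\]
Boundedness excludes $t_\pm=-r$, and so $b_\pm\ge a_\pm$ by \eqref{eq:fp}. Then
$\bar b_\pm\ge a_\pm/2$, which excludes $t_\pm=r$. Thus $b_\pm=a_\pm$.

Since $|X^\perp|<r$, the matrix $E$ is the traceless part of $X^\perp$. By
Theorem~\ref{thm:matrix}(c), $P-X=E_0-X^\perp$ is a multiple of $I$. As
$\la A,P-X\ra=0$, it vanishes.
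\end{proof}

\subsection*{End of the proofs}
Put $w=u-\phi_0$. By Lemma~\ref{lem:XP} and \eqref{eq:Lphi},
$\cL\phi_0=(1-\zeta)\cL u$ and $\cL w=\zeta\cL u$. So $L_0\phi_0=0$ in
$C_0(r_1)$ and, by \eqref{eq:harm}, $L_0w=0$ outside the closure of
$C_0(5r_0/2)$. In particular, $w$ is continuous on $\Sigma$.

Let $\psi=|x|^{-\varepsilon}\psi_0$. By \eqref{eq:psi}, $L_0\psi<0$ outside
$C_0(r_0)$, and $L_0\psi\le Nn|x|^{-2}\psi$ everywhere. Hence
\begin{equation}\label{eq:strict}
L_0\psi<\lambda|x|^{-2}\chi_0\psi\qquad\text{for all }x\ne0 .
\end{equation}
Suppose that $w/\psi$ attains a positive maximum $\tau$ at $x_0$. If
$x_0\notin C_0(3r_0)$, then $0=L_0w\le\tau L_0\psi<0$ at $x_0$, which is
absurd. If $x_0\in C_0(3r_0)$, then $\tau\le e^{-cn}$ by
Lemmas~\ref{lem:bar}(iii) and~\ref{lem:phi}. The smooth function
$\phi_0+\tau\psi$ touches $u$ from above at $x_0$, and \eqref{eq:lin} applies
to it. By \eqref{eq:pen}, at $x_0$
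\[
\tau L_0\psi=F[\phi_0+\tau\psi]\ge\lambda|x|^{-2}\chi_0\tau\psi ,
\]
contrary to \eqref{eq:strict}. A negative minimum is excluded in the same way.
Thus $u=\phi_0$, and by symmetry the right-hand side of \eqref{eq:pen} is zero.
We have shown that $F[u]=0$ in $\bR^d\setminus\{0\}$.

Near $A$ on $\Gamma$ we have $u=q_0+o(1)$, where $q_0(A)=0$ and $P\ne0$. Hence
$u$ takes both signs. It is even and homogeneous of degree $\gamma\in(1,2)$. If
a $C^2$ function $\varphi$ touched $u$ from above at the origin, we would have
$u(x)\le(\varphi(x)+\varphi(-x))/2=O(|x|^2)$, which is false. The same holds
from below. Therefore $u$ is a viscosity solution of $F[u]=0$ in all of
$\bR^d$.

The choice $F=F_0$ proves Theorem~\ref{thm:22}. The ellipticity constant does
not depend on $n$ because $y\in\cY$.

For Theorem~\ref{thm:tree}(ii), take a vertex $e$ with two nonterminal children
$e',e''$. Replacing $u$ by $-u$ interchanges the marks, so we may assume that
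$e$ is marked $\min$. Attach $L_0$ to all leaves in the subtree of one child of
$e'$, and $L_2$ to the other leaves below $e'$. Treat $e''$ in the same way
with $L_1,L_3$. Every remaining leaf lies in a subtree which branches off the
path from the root to $e$, possibly at $e$ itself. Attach $L_+$ to this leaf if
the branching vertex is marked $\min$, and $L_-$ otherwise. The resulting
operator is of the kind fixed in Section~\ref{sec:gram}, and the above
construction applies to it. \qed

\section{Proof of Theorem \ref{thm:nested}}\label{sec:reg}

The notation of Sections \ref{sec:matrix}--\ref{sec:sing} is no longer in
force. All operators are $\delta_0$-elliptic, and $\cM^\pm$ are the
corresponding Pucci operators. We use the following results from \cite{CC95}:
the Alexandrov--Bakelman--Pucci estimate (Theorem 3.2), the weak Harnack
inequality and the local maximum principle (Theorem 4.8), the interior H\"older
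estimate, and the Evans--Krylov theorem. A solution of $F[u]=0$ in $B_1$
satisfies $|F(0)|\le N\sup|u|$, as one sees by touching it with paraboloids.

We need two more facts about such solutions. First, they have second-order
Taylor expansions almost everywhere \cite{Tr}; at such points viscosity
inequalities hold for the pointwise Hessian. Second, let $\Theta(x)$ be the
least opening of a paraboloid which lies above $u$ in $B_{4R}$ and touches it
at $x$. By Lin's estimate (\cite{Li}, \cite[Section 7.1]{CC95}), for some
$p=p(d,\delta_0)>0$,
\begin{equation}\label{eq:lin2}
\Big(R^{-d}\int_{B_{2R}}\Theta^p\,dx\Big)^{1/p}
\le N\Big(R^{-2}\sup_{B_{4R}}|u|+|F(0)|\Big).
\end{equation}

Put $e(R)=R^{-2}\inf_q\sup_{B_R}|u-q|$, where $q$ runs through the polynomials
of degree at most two.

\begin{lemma}\label{lem:excess}
There are $\theta\in(0,1/4)$ and $\eta>0$, depending only on $d$ and
$\delta_0$, with the following property. Let $H$ be concave, let $u$ be
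bounded, and let $F[u]=0$ and $H[u]\ge0$ in $B_R$. If
$|\{H(D^2u)>0\}\cap B_R|\le\eta|B_R|$, then $e(\theta R)\le e(R)/2$.
\end{lemma}

\begin{proof}
Subtracting a polynomial and rescaling, we may assume that $R=1$ and
$\sup|u|=e(1)=1$. By the Evans--Krylov theorem there is $\theta$ such that
$e(\theta)\le1/4$ for all solutions of concave equations bounded by $1$.
Suppose that the lemma fails for this $\theta$, with $u_j,F_j,H_j$ and
$\eta_j\to0$. The numbers $F_j(0)$ are bounded, and $H_j(0)$ are bounded below.
Along a subsequence $u_j\to u$ and $H_j\to H$ locally uniformly, where $H$ is
concave or identically $+\infty$, and $H[u]\ge0$.

Let a quadratic polynomial $\varphi$ with $H(D^2\varphi)>0$ touch $u$ from
below. We may assume that the touching is strict. Since
$\cM^-(D^2(u_j-\varphi))\le N$, the Alexandrov--Bakelman--Pucci estimate shows
that the lower contact set of $u_j-\varphi$ in a small ball has measure bounded
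away from zero. Almost everywhere on this set $D^2u_j\ge D^2\varphi$, and hence
$H_j(D^2u_j)>0$ for large $j$. This contradicts $\eta_j\to0$. Thus $H$ is
finite and $H[u]=0$. Then $e(\theta)\le1/4$ for $u$, whereas $e(\theta)>1/2$
for all $u_j$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:alt}
There is $\chi_0=\chi_0(d,\delta_0)\in(0,1)$ with the following property. Let
$H$ be concave, $L$ linear, and $f$ constant. Suppose that in $\bR^d$
\[
F[u]=0,\qquad H[u]\ge0,\qquad \min(H[u],Lu+f)\le0,\qquad
|u|\le N(1+|x|)^{2+\chi_0}.
\]
Then either $Lu+f\le0$ in $\bR^d$, or $u$ is a polynomial of degree at most
two.
\end{lemma}

\begin{proof}
Adding a quadratic polynomial to $u$ and shifting the arguments of $F$ and $H$,
we may assume that $f=0$. For $h\in(0,1]$ let
\[
u_h=(1-h^2L)^{-1}u,\qquad w_h=h^{-2}(u_h-u)=Lu_h .
\]
Here $u_h$ is the convolution of $u$ with $h^{-d}K(\cdot/h)$, where $K$ is an
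even probability density with exponential decay. Since $u$ is locally H\"older
continuous, $u_h\in C^2$. The function $H$ is an infimum of affine functions,
and linear inequalities with constant coefficients survive convolution. Hence
$H[u_h]\ge0$.

We claim that $\cM^+(D^2w_h^+)\ge0$. Let $\varphi$ touch $w_h$ from above at a
point where $w_h>0$. Then $u_h-h^2\varphi$ touches $u$ from below. So at this
point either $H[u_h-h^2\varphi]\le0\le H[u_h]$, or
$h^2L\varphi\ge Lu_h=w_h>0$. In both cases $\cM^+(D^2\varphi)\ge0$, and the
claim follows.

For $R\ge1$ and $x\in B_{2R}$, split the convolution at distance $R$ from $x$.
Since $K$ is even, we get $w_h(x)\le N\Theta(x)+N$. By \eqref{eq:lin2} and the
local maximum principle,
\[
M_h(R):=\sup_{B_R}w_h^+\le NR^{\chi_0},
\]
where $N$ is independent of $h$ and $R$. Put $R_i=\theta^{-i}$, with $\theta$
from Lemma~\ref{lem:excess}. Let $h\to0$ along a sequence for which
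$M_h(R_i)\to M_i$ for every $i\ge0$. The sequence $M_i$ is nondecreasing, and
$M_i\le N\theta^{-\chi_0i}$. If all $M_i$ vanish, then $Lu\le0$ in the sense of
distributions and hence in the viscosity sense.

Otherwise fix any $i_0$ with $M_{i_0}>0$, and let $i\ge i_0$. Apply the weak
Harnack inequality to the supersolution $M_h(R_{i+1})-w_h^+$, which is
nonnegative in $B_{R_{i+1}}$. We get
\[
\big|\{w_h\le M_h(R_{i+1})/2\}\cap B_{R_i}\big|
\le N_1\big(1-M_h(R_i)/M_h(R_{i+1})\big)^{p_1}|B_{R_i}|,
\]
where $N_1$ and $p_1>0$ depend only on $d$ and $\delta_0$. At points of twice
differentiability $w_h\to Lu$, and $H(D^2u)>0$ implies $Lu\le0$. By Fatou's
lemma,
\[
\big|\{H(D^2u)>0\}\cap B_{R_i}\big|\le N_1(1-M_i/M_{i+1})^{p_1}|B_{R_i}| .
\]
By Lemma~\ref{lem:excess} there is $\eta_1=\eta_1(d,\delta_0)>0$ such that
$e(R_{i-1})\le e(R_i)/2$ unless $M_{i+1}\ge(1+\eta_1)M_i$. The growth bound on
$M_i$ shows that the number of such exceptional indices in $(i_0,l]$ is at most
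$N_2\chi_0l+O(1)$ as $l\to\infty$, where $N_2=N_2(d,\delta_0)$. For every index
we have $e(R_{i-1})\le\theta^{-2}e(R_i)$. Therefore
\[
e(R_{i_0})\le N2^{-l}(2\theta^{-2})^{N_2\chi_0l}\theta^{-\chi_0l},
\]
which tends to zero as $l\to\infty$ if $\chi_0$ is small. Since $i_0$ can be
taken arbitrarily large, $u$ is a polynomial of degree at most two.
\end{proof}

We decrease $\chi_0$, if necessary, so that it is less than the Evans--Krylov
exponent.

\begin{lemma}\label{lem:liouville}
Let $F\in\cN_k$ be finite, $F[u]=0$ in $\bR^d$, and
$|u|\le N(1+|x|)^{2+\chi_0}$. Then $u$ is a polynomial of degree at most two.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$ apply the Evans--Krylov estimate in large
balls. Let $k\ge2$ and $F\notin\cN_{k-1}$. Two consecutive minima can be merged
into one, and so can two consecutive maxima. Hence, after replacing $u$ by $-u$
if necessary,
\[
F=\min\big(H_1,\max(H_2,F')\big),
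\]
where $H_1$ is concave, $H_2$ is convex, and both are finite. Moreover,
$F'=-\infty$ if $k=2$, and $F'=\min(H_3,F'')$ with $H_3$ concave and
$F''\in\cN_{k-3}$ if $k\ge3$. It follows that
\[
\tilde F:=\max\big(H_2,\min(H_1,F')\big)\in\cN_{k-1},\qquad
F\le\tilde F\le\max(H_2,F).
\]
The operator $H_2[u]$ is a supremum of $\delta_0$-elliptic expressions $Lu+f$.
Lemma~\ref{lem:alt}, with $H=H_1$, applies to each of them. So either $u$ is a
polynomial of degree at most two, or $H_2[u]\le0$. In the second case
$\tilde F[u]=0$, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nested}]
We claim that there is an integer $l=l(d,\delta_0,k)\ge2$ such that, for every
finite $F\in\cN_k$ and every bounded solution in $B_R$,
\begin{equation}\label{eq:decay}
e(2^{-l}R)\le\tfrac12\max_{0\le i\le l}e(2^{-i}R).
\end{equation}
Suppose not. The class $\cN_k$ is preserved by $F\mapsto t^{-1}F(t\,\cdot+M)$,
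$t>0$. So for every $l$ there are $F_l\in\cN_k$ and a solution $u_l$ in
$B_{2^l}$ with $e(2^i)\le1$ for $0\le i\le l$ and
$\sup_{B_1}|u_l|=e(1)>1/2$. Comparing the best approximating polynomials in
consecutive balls, we find that $|u_l|\le N(1+i)4^i$ in $B_{2^i}$.

Along a subsequence, each of the $k$ operators forming $F_l$ converges locally
uniformly, either to a finite operator or to $\pm\infty$. Since $F_l(0)$ is
bounded, $F_l$ converges to a finite $F\in\cN_k$. Along a further subsequence
$u_l$ converges locally uniformly to a solution of $F[u]=0$ in $\bR^d$ with
$e(1)\ge1/2$ and $|u|\le N(1+|x|)^2\log(2+|x|)$. This contradicts
Lemma~\ref{lem:liouville}.

Iterating \eqref{eq:decay} in balls centered at any point of $B_{1/2}$, we get
$e(R)\le NR^{1/l}\sup_{B_1}|u|$ for $R\le1/2$. By the characterization of
H\"older spaces through polynomial approximation, this is \eqref{eq:est} with
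$\chi=1/l$.
\end{proof}

\end{document}
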